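\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\la}{\lessapprox}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Acoustic Limit for Renormalized Solutions of the\\ Boltzmann Equation beyond the Square Root Scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}
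\maketitle

\begin{abstract}
We prove the acoustic limit for renormalized solutions of the cutoff Boltzmann equation with fluctuations of size $\eps^m$, where $\eps$ is the Knudsen number and $\frac14<m\le1$. The size of the data is measured only by their relative entropy. Earlier results require either $m\ge\frac12$ or smooth solutions. The proof confines the states far from equilibrium to a small family of space-time balls, and follows the entropy of the gas that never enters them. The range $0<m\le\frac14$ remains open.
\end{abstract}

\section{Introduction and Main Results}

This paper concerns weak solutions of the Boltzmann equation with a small Knudsen number $\eps>0$,
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=\frac1\eps Q(F),\qquad x\in\T^3=\R^3/\mathbf Z^3,\quad v\in\R^3 .
\end{equation}
With $F_*,F',F'_*$ denoting the values of $F$ at $v_*,v',v'_*$, the collision operator is
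\[
Q(F)=\int_{\R^3}\int_{\mathbf S^2}(F'F'_*-FF_*)\,\mathsf b\,d\omega\,dv_*,\qquad
v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\,\omega .
\]
We assume that $\mathsf b=|v-v_*|^\gamma b(\cos\vartheta)$, where $\vartheta$ is the angle between $\omega$ and $v-v_*$, and
\begin{equation}\label{kernel}
-3<\gamma\le1,\qquad 0<b_0\le b\le b_1<\infty .
\end{equation}
Both hard and soft potentials are allowed. Hard spheres correspond to $\gamma=1$ and constant $b$.

\subsection{Renormalized Solutions}

Let $M=(2\pi)^{-3/2}e^{-|v|^2/2}$, and write $H(F|N)=\iint(F\log\frac FN-F+N)\,dv\,dx$ for the relative entropy. Put
\[
q=\sqrt{F'F'_*}-\sqrt{FF_*},\qquad d\lambda=\mathsf b\,d\omega\,dv_*\,dv,\qquad D=\int q^2\,d\lambda .
\]
Since $(\sqrt y-\sqrt{y'})^2\le\frac14(y-y')\log(y/y')$, the function $D(t,x)$ is bounded by Boltzmann's entropy production.

For every $F_0\ge0$ with $H(F_0|M)<\infty$, the theory of DiPerna and Lions \cite{DL,DL2}, as completed by Lions and Masmoudi \cite{LM}, provides a nonnegative $F\in C([0,\infty);L^1_{x,v})$ with $F(0)=F_0$ and the following properties (see also the survey \cite{Go}).
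\begin{itemize}
\item[(S1)] For a.e.\ $(x,v)$, the function $t\mapsto F(t,x+tv,v)$ is locally absolutely continuous, with derivative $\eps^{-1}Q(F)(t,x+tv,v)$. This is the mild form of the renormalized equation.
\item[(S2)] For all $t\ge0$, $\;H(F(t)|M)+\eps^{-1}\int_0^t\int D\,dx\,dt'\le H(F_0|M)$.
\item[(S3)] There is a measure $\mathfrak m$ with values in the nonnegative symmetric matrices, with $\int_{\T^3}\operatorname{tr}\mathfrak m(t)\le2H(F_0|M)$ for a.e.\ $t$, such that
\[
\partial_t\!\int F\,dv+\nabla_x\!\cdot\!\int vF\,dv=0,\qquad
\partial_t\!\int vF\,dv+\nabla_x\!\cdot\!\Big(\int v\otimes v\,F\,dv+\mathfrak m\Big)=0 .
\]
\end{itemize}
By a \emph{renormalized solution} we mean any such $F$. No local energy balance is assumed.

We consider solutions $F=F^\eps$ whose data satisfy
\begin{equation}\label{data}
H(F^\eps_0|M)\le C_0\delta^2,\qquad\text{and we write}\qquad F^\eps=M+\delta G^\eps .
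\end{equation}
If $\delta=\delta_\eps\to0$, then $G^\eps$ is expected to approach
\begin{equation}\label{G}
G=\Big\{\sigma+u\cdot v+\theta\,\frac{|v|^2-3}2\Big\}M,
\end{equation}
where $(\sigma,u,\theta)$ solves the acoustic system
\begin{equation}\label{acoustic}
\partial_t\sigma+\nabla\cdot u=0,\qquad \partial_tu+\nabla(\sigma+\theta)=0,\qquad \tfrac32\partial_t\theta+\nabla\cdot u=0 .
\end{equation}
This system generates a unitary group for the norm $\big(\int(\sigma^2+|u|^2+\frac32\theta^2)\,dx\big)^{1/2}$.

\subsection{Main Theorems}

Take $\delta=\eps^m$. The formal derivation of \eqref{acoustic} works for every $m>0$. Guo, Jang and Jiang \cite{GJJ} justified it for $0<m<1$, with an error $O(\eps/\delta+\delta)$ in $L^2\cap L^\infty$. Their solutions are built from a Hilbert expansion around a smooth Euler flow, so the data are smooth and specially prepared. This approach has since been extended to the half-space \cite{GHW} and to mixtures \cite{WWX}. Classical solutions with $m=1$ are treated in \cite{JJ}.

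For general data satisfying \eqref{data}, Bardos, Golse and Levermore \cite{BGL} proved the limit for $m>1$, and Golse and Levermore \cite{GL} for $m>\frac12$. Jiang, Levermore and Masmoudi \cite{JLM} reached $m=\frac12$. The range $m<\frac12$ is stated as an open problem in \cite{GJJ,JLM}, and to our knowledge no part of it has been settled. The same threshold appears in recent work on Fermi--Dirac particles \cite{Sa}. It arises because the defect in the renormalized conservation laws is bounded by $\delta^2/\sqrt\eps$, and this has to be small compared with $\delta$.

We show that it is enough for $\delta^2/\sqrt\eps$ to be small compared with $1$, up to a factor $\eps^{-o(1)}$. Throughout the paper we use the notation
\begin{equation}\label{param}
V=\log\frac1\eps,\qquad \Lambda=e^{\sqrt V},\qquad \mu=\frac{\delta^2}{\sqrt\eps},\qquad
\mathcal R=\Lambda^{C_1}\big(\delta\eps^{-1/4}+\eps^{1/4}\big).
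\end{equation}
Here $C_1$ is a large constant depending only on the kernel, on $C_0$ and on the final time $\tau$. Note that $\Lambda=\eps^{-o(1)}$, so $\mathcal R\to0$ if $\delta\le\eps^m$ with $m>\frac14$.

\begin{theorem}\label{main}
Assume \eqref{kernel}. Let $\tau>0$ and $\eps\le\delta\le\eps^m$ with $m>\frac14$. Let $F^\eps$ be any renormalized solutions satisfying \eqref{data}. Let $(\sigma,u,\theta)$ solve \eqref{acoustic} with data $(\sigma^0,u^0,\theta^0)\in L^2(\T^3)$, and let $G$ be given by \eqref{G}.
\begin{itemize}
\item[(i)] Suppose that $\int(1,v,\frac13|v|^2-1)\,G^\eps(0)\,dv\to(\sigma^0,u^0,\theta^0)$ in the sense of distributions. Then the same moments of $G^\eps(t)$ converge to $(\sigma,u,\theta)(t)$ in the sense of distributions for every $t\in[0,\tau]$. Moreover $\jv^2G^\eps\to\jv^2G$ weakly in $L^1([0,\tau]\times\T^3\times\R^3)$.
\item[(ii)] If in addition $\delta^{-2}H(F_0^\eps|M)\to\frac12\int(|\sigma^0|^2+|u^0|^2+\frac32|\theta^0|^2)\,dx$, then
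\[
\sup_{0\le t\le\tau}\|\jv^2(G^\eps-G)(t)\|_{L^1_{x,v}}\to0 .
\]
\item[(iii)] Suppose that $(\sigma,u,\theta)\in C^2([0,\tau]\times\T^3)$, and let $M^\delta=M\exp(\delta G/M)$. For small $\eps$ and all $t\in[0,\tau]$,
\[
\|\jv^2(G^\eps-G)(t)\|^2_{L^1_{x,v}}+\frac{H(F^\eps(t)|M^\delta(t))}{\delta^2}
\le C\Big\{\frac{H(F_0^\eps|M^\delta(0))}{\delta^2}+\mathcal R\Big\},
\]
where $C$ depends on $\tau$, $C_0$, the kernel and the $C^2$ norm of $(\sigma,u,\theta)$.
\end{itemize}
\end{theorem}

\noindent{\bf Remark.} For $\frac14<m<1$, Theorem \ref{main} removes the smoothness and the preparation of the data from the main theorem of \cite{GJJ}. The convergence is in $L^1$, as is natural for such data. Unlike \cite{GJJ,GL,JLM}, we need a positive lower bound on $b$, and unlike \cite{GL,JLM} we use the momentum equation in (S3). Amplitudes $\delta<\eps$ are treated in \cite{GL,JLM}.

We do not reach the conjectured range $m>0$. In the proof, $\mu$ bounds the mass of gas that ever passes through a state far from $M$. For $m\le\frac14$ this bound allows all of the gas to do so.\medskip

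By (S3), four of the five equations in \eqref{acoustic} present no difficulty. The fifth says that the linearized entropy $\frac32\theta-\sigma$ does not depend on time. Its kinetic counterpart is
\[
\mathcal S(t,x)=\int\frac{|v|^2-5}2\,(F-M)\,dv ,
\]
and our main technical result is the following estimate.

\begin{theorem}\label{entropy}
Assume \eqref{kernel}. Let $F$ satisfy {\rm(S1)}, {\rm(S2)} and \eqref{data}, with $\eps\le\delta\le\eps^{1/4}$ and $\eps$ small. Then for all $\varphi\in C^1(\T^3)$,
\begin{equation}\label{Sest}
\sup_{0\le t\le\tau}\Big|\int\varphi\,\big(\mathcal S(t)-\mathcal S(0)\big)\,dx\Big|\le\delta\,\mathcal R\,\|\varphi\|_{C^1}.
\end{equation}
\end{theorem}

The proof, in Section 2, has two steps. First we find space-time balls whose radii satisfy $\sum R_l^3\le\Lambda^C\mu$, and outside which the gas has smooth fluid variables with an approximately transported entropy. Then we discard the gas that enters these balls. Its mass is about $\mu$, and the entropy fluctuation is $O(\delta)$ in $L^2$, so this costs $\delta\sqrt\mu$ and not $\mu$. Theorem \ref{main} is deduced in Section 3.

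Several ingredients come from earlier work. The symmetrization in Lemma \ref{collision} follows \cite{GL,GS}. Lemma \ref{cover} rests on the velocity averaging method of \cite{GLPS}. Lemma \ref{osc} is a kinetic analogue of the Korn--Poincar\'e inequality for functions with a small jump set \cite{CCF}, written in the pointwise form of \cite{Ha}. The passage from weak to strong convergence by relative entropy is that of \cite{BGL,GL}.

\section{Conservation of the Entropy Mode}

Constants $c,C$ depend only on $\tau$, $C_0$ and the kernel. We write $A\la A'$ if $A\le C\Lambda^CA'$. Thus every power of $V$ is $\la1$, while $e^{-cV^2}$ is smaller than every power of $\eps$. Note that $\eps\delta\le\delta^2\le\delta\sqrt\mu\le\mu$.

We write $z=(t,x)$, $\hat v=(1,v)$ and $\cT=\partial_t+v\cdot\nabla_x$. The gradients in $z$ and in $x$ are $\partial$ and $\nabla$. Balls in $\R\times\T^3$ are denoted by $\cB(z,r)$, and $B_R=\{|v|\le R\}$. Set
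\[
h=\sqrt F-\sqrt M,\qquad \cE=\int\jv^2h^2\,dv .
\]
We have $h^2\le F\log\frac FM-F+M$, and Young's inequality gives $\frac14|v|^2F\le F\log\frac FM-F+M+Me^{|v|^2/4}$. Hence, for every $t$,
\begin{equation}\label{basic}
\iint h^2+\iint_{|v|>V}\jv^2F\le C\delta^2,\qquad \int\cE\,dx\la\delta^2,\qquad\text{and}\qquad \int_0^\infty\!\!\int D\le C\eps\delta^2 .
\end{equation}
In particular $\iint\jv^2F\le C$ and $\|\mathcal S(t)\|_{L^1}\la\delta$. So \eqref{Sest} is trivial unless $\mu$ is smaller than a large negative power of $\Lambda$, and we assume this until the end of the section. Every family of balls with $\sum r^3\la\mu$ constructed below then has radii less than $\frac1{100}$.

The two steps of the proof are the following lemmas.

\begin{lemma}[Fluid variables]\label{fluid}
There are finitely many closed balls $\cB(z_l,R_l)$ with $R_l\ge\eps$ and $\sum R_l^3\la\mu$, whose complement $\Omega$ in $[0,\tau]\times\T^3$ has the following property. There are smooth functions $\rho,\fu,s,J,e_0,e_1$ on $\Omega$, with $\frac12\le\rho\le2$ and $|\fu|\le1$, such that
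\begin{gather}
\partial_t\rho+\nabla\cdot(\rho\fu)=e_0,\qquad \rho(\partial_t+\fu\cdot\nabla)s=\nabla\cdot J+e_1,\label{euler}\\
\|J\|_{L^2(\Omega)}+\eps\|\nabla s\|_{L^2(\Omega)}\la\sqrt\eps\,\delta,\qquad \|e_0\|_{L^1(\Omega)}+\|e_1\|_{L^1(\Omega)}\la\delta\sqrt\mu .\label{errors}
\end{gather}
For every $t\in[0,\tau]$, on the time slice $\Omega_t$,
\begin{equation}\label{slice}
\|(\rho-1,\fu,s)\|_{L^2(\Omega_t)}\le C\delta,\qquad
\Big|\int_{\Omega_t}\varphi s\,dx-\int_{\T^3}\varphi\,\mathcal S(t)\,dx\Big|\la\delta\sqrt\mu\,\|\varphi\|_{C^1}.
\end{equation}
\end{lemma}

\begin{lemma}[Survival weight]\label{weight}
There is a smooth $W:[0,\tau]\times\T^3\to[0,1]$, with support in $\Omega$, such that
\[
\rho(\partial_t+\fu\cdot\nabla)W\le\eps\Delta W,\qquad
\sup_t\int(1-W)\,dx+\eps\int_0^\tau\!\!\int|\nabla W|^2\la\mu .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{entropy}]
Writing $\varphi$ as a difference, we may assume $\varphi\ge0$ and $\|\varphi\|_{C^1}\le1$. Let
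\[
a=\eps^{1/4}=\delta/\sqrt\mu,\qquad \Psi(s)=a\pm a\sin(s/a).
\]
Then $0\le\Psi\le2a$, $|\Psi'|\le1$, $|\Psi''|\le1/a$ and $|\Psi(s)-a\mp s|\le s^2/a$. Put $\mathcal I(t)=\int\rho W\varphi\Psi(s)\,dx$. Since $\varphi\Psi\ge0$, \eqref{euler} and Lemma \ref{weight} give
\[
\mathcal I'\le\int\Big\{-\eps\nabla W\cdot\nabla(\varphi\Psi)+\rho W\Psi\,\fu\cdot\nabla\varphi-J\cdot\nabla(W\varphi\Psi')+W\varphi(\Psi'e_1+\Psi e_0)\Big\}dx .
\]
We integrate in time and use \eqref{errors}, \eqref{slice} and $\|\nabla W\|_2\la\sqrt{\mu/\eps}$. Up to a factor $C\Lambda^C$, the four terms are bounded by
\[
\delta\sqrt\mu+a\sqrt{\eps\mu},\qquad a\delta,\qquad \delta\sqrt\mu+\sqrt\eps\,\delta+\delta^2/a,\qquad \delta\sqrt\mu .
\]
Thus $\mathcal I(t)-\mathcal I(0)\la\delta(\sqrt\mu+a)$.

At each time, replacing $\rho$ by $1$ in $\mathcal I$ costs $Ca\delta$, and replacing $\Psi$ by $a\pm s$ costs $C\delta^2/a$. Removing $W$ then costs $a\int(1-W)+\int_{\Omega_t}(1-W)|s|\la a\mu+\delta\sqrt\mu$. Therefore, by \eqref{slice},
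\[
\Big|\mathcal I(t)-a\int\varphi\mp\int\varphi\,\mathcal S(t)\Big|\la\delta(\sqrt\mu+a).
\]
It follows that $\pm\int\varphi(\mathcal S(t)-\mathcal S(0))\la\delta(\sqrt\mu+a)$ for both signs, which is \eqref{Sest}.
\end{proof}

\subsection{Estimates in the Velocity Variable}

In this subsection $z$ is fixed, and $F=F(v)\ge0$ has finite mass, finite energy and $D<\infty$. Let $\zeta=(1,v,\frac12|v|^2)$ and $\nu=\jv^\gamma$. For small $\alpha\in\R^5$ put
\[
M_\alpha=Me^{\alpha\cdot\zeta},\qquad E_\alpha=\int\nu\,(\sqrt F-\sqrt{M_\alpha})^2\,dv .
\]
Recall that $\int M_\alpha(v_*)|v-v_*|^\gamma dv_*\le C\nu(v)$. We also need that, for every $v_*$ and every $\mathcal A\subset\R^3$,
\begin{equation}\label{measure}
\big|\{(v,\omega)\in B_R\times\mathbf S^2:\ v'\in\mathcal A\text{ or }v'_*\in\mathcal A\}\big|\le CR^{3/2}|\mathcal A|^{1/2}.
\end{equation}
Indeed, for fixed $\omega$ the map $v\mapsto v'$ is injective on $\{\cos\vartheta>-1\}$ and has Jacobian $(1+\cos\vartheta)/8$, as in \cite{ADVW}. Splitting at $1+\cos\vartheta=y$ gives the bound $C|\mathcal A|/y+CR^3y$, which we optimize in $y$. For $v'_*$, replace $\omega$ by $-\omega$.

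The next lemma assumes no bound on the size of the mass or the energy of $F$.

\begin{lemma}\label{coercive}
There is a constant $R_0$ such that the following holds for small $\eps$. If
\begin{equation}\label{mostly}
\big|\{v\in B_{R_0}:\ |\sqrt{F/M}-1|>\Lambda^{-1}\}\big|\le\Lambda^{-1},
\end{equation}
then there is $\alpha\in\R^5$, depending measurably on $F$, with
\begin{equation}\label{alpha}
|\alpha|\le\Lambda^{-1/2},\qquad |\alpha|\le C\|h\|_{L^2_v}+\eps^{10},\qquad E_\alpha\la D+\eps^{10}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cW=\{v\in B_{R_0}:|\sqrt{F/M}-1|\le\Lambda^{-1}\}$.

\emph{Step 1: bounded velocities.} Let $R\le R_0-1$ and $v_*\in B_R$. For $v\in B_1$ we have $v',v'_*\in B_{R_0}$. By \eqref{measure} and \eqref{mostly}, the set of $(v,\omega)\in B_1\times\mathbf S^2$ with $|v-v_*|\ge\frac12$ and $v,v',v'_*\in\cW$ has measure at least $1$. On this set $\mathsf b\ge c_R$ and $|h(v_*)|\le C_R(|q|+\Lambda^{-1})$. Hence
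\begin{equation}\label{core}
\int_{B_R}h^2\,dv\le C_R(D+\Lambda^{-2}).
\end{equation}

\emph{Step 2: large velocities.} Let $\mathsf t(R)=\int_{|v|\ge R}\nu F\,dv$. We claim that, with constants independent of the large number $R_0$,
\begin{equation}\label{tail}
\mathsf t(R)\le C(D+e^{-cR^2})\qquad\text{for all }R\ge0 .
\end{equation}
Set $\Xi(v,v_*)=\sqrt{FF_*}-\frac1{4\pi}\int\sqrt{F'F'_*}\,d\omega$. By Jensen's inequality, $\iint\Xi^2|v-v_*|^\gamma\le CD$. The spherical mean in $\Xi$ depends only on $v+v_*$ and $|v-v_*|$.

Fix a large $R_1$ and tile $\R^3$ by unit cubes $\mathcal K$ with centers $v_{\mathcal K}$. If $|v_{\mathcal K}|\ge100R_1$, let $O$ be a rotation about an axis orthogonal to $v_{\mathcal K}$ with $|(O-\mathrm{Id})v_{\mathcal K}|=2R_1$. Then $\|O-\mathrm{Id}\|\le\frac1{50}$. Define
\[
\tilde v=v+\tfrac12(O-\mathrm{Id})(v-v_*),\qquad \tilde v_*=v_*-\tfrac12(O-\mathrm{Id})(v-v_*).
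\]
This is a linear isometry of $\R^6$ which preserves $v+v_*$ and $|v-v_*|$. Consequently
\begin{equation}\label{swap}
F(v)F(v_*)\le3F(\tilde v)F(\tilde v_*)+3\,\Xi(v,v_*)^2+3\,\Xi(\tilde v,\tilde v_*)^2 .
\end{equation}
For $v\in B_1$ and $v_*\in\mathcal K$ we have
\[
\tfrac12R_1\le|\tilde v|\le2R_1,\qquad |\tilde v_*-v_{\mathcal K}|\le2R_1,\qquad |\tilde v_*|^2\ge|v_*|^2-4R_1^2,
\]
and $|v-v_*|^\gamma$, $\nu(v_*)$, $\nu(\tilde v_*)$ are comparable. For fixed $v_*$, the map $v\mapsto\tilde v$ is affine with determinant at least $\frac12$. So $\{v\in B_1:v,\tilde v\in\cW\}$ has measure at least $1$. On this set $F(v)\ge c$ and $F(\tilde v)\le Ce^{-R_1^2/8}$.

Multiply \eqref{swap} by $|v-v_*|^\gamma$, integrate over these $v$ and over $v_*\in\mathcal K$ with $|v_*|\ge R$, and sum over $\mathcal K$. The images of the sets $B_1\times\mathcal K$ overlap at most $CR_1^3$ times. For $R\ge R_2:=101R_1$ we get
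\[
\mathsf t(R)\le CR_1^3D+CR_1^6e^{-R_1^2/8}\,\mathsf t\big(\sqrt{R^2-4R_1^2}\,\big).
\]
Fix $R_1$ so that the last coefficient is at most $\frac12$, and require $R_0\ge R_2+1$. By \eqref{core}, $\mathsf t(0)\le\mathsf t(R_2)+C(1+D)$. Since $\mathsf t(0)$ is finite, the inequality with $R=R_2$ gives $\mathsf t(0)\le C(1+D)$. Iterating the inequality now gives \eqref{tail}.

\emph{Step 3: choice of $\alpha$.} If $D>\Lambda^{-2}$, take $\alpha=0$. Then $E_0\le C(1+D)\la D$.

Suppose that $D\le\Lambda^{-2}$, and let $\tilde F=F\one_{B_V}$. Using \eqref{core}, and \eqref{tail} on shells of unit width, we find
\[
\int\jv(\sqrt{\tilde F}-\sqrt M)^2\,dv\le(C_{R_0}+CV^5)\Lambda^{-2}+Ce^{-cR_0^2}.
\]
This is smaller than any prescribed constant if $R_0$ is large and then $\eps$ is small. By the implicit function theorem there is a unique small $\alpha$, depending continuously on $\sqrt{\tilde F}\in L^2$, such that
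\[
\sqrt{\tilde F}=\sqrt{M_\alpha}\,(1+\phi),\qquad \int\phi\,\zeta M_\alpha\,dv=0,\qquad |\alpha|\le C\|\sqrt{\tilde F}-\sqrt M\|_2 .
\]
The norm $\|\phi\|=(\int\jv\phi^2M_\alpha)^{1/2}$ is then small as well.

Let $\tilde q$ and $\tilde D$ be defined from $\tilde F$ and the hard sphere kernel $|v-v_*|$. Where $|v|^2+|v_*|^2\le V^2$ we have $\tilde q=q$ and $|v-v_*|\le CV^4\mathsf b$. Elsewhere we use $\tilde q^2\le\tilde F\tilde F_*+\tilde F'\tilde F'_*$, symmetry and \eqref{tail} with $R=V/2$. This gives $\tilde D\le CV^4(D+e^{-cV^2})$. On the other hand,
\[
\tilde q=\sqrt{M_\alpha M_{\alpha*}}\,\big(\phi'+\phi'_*-\phi-\phi_*+\phi'\phi'_*-\phi\phi_*\big).
\]
The classical coercivity estimate for hard spheres \cite{Gr} states that
\[
\int(\phi'+\phi'_*-\phi-\phi_*)^2|v-v_*|M_\alpha M_{\alpha*}\,d\omega\,dv_*\,dv\ge c\|\phi\|^2
\]
when $\phi$ is orthogonal to $\zeta$. It is uniform for small $\alpha$, by translation and dilation. Since $|v-v_*|\le C\jv\langle v_*\rangle$, we obtain $c\|\phi\|\le\tilde D^{1/2}+C\|\phi\|^2$. Thus $\|\phi\|^2\le C\tilde D$, and with \eqref{tail}, $E_\alpha\le CV^4D+\eps^{10}$.

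Finally, comparing $\sqrt{M_\alpha}$ with $\sqrt F$ on $\cW\cap B_1$ gives $|\alpha|\le C(\Lambda^{-1}+\sqrt{E_\alpha})\le CV^2\Lambda^{-1}\le\Lambda^{-1/2}$.
\end{proof}

Fix a smooth $\beta:[0,\infty)\to[\frac14,4]$ with $\beta(y)=y$ on $[\frac12,2]$, $0\le\beta'\le1$, and $\beta'=0$ outside $[\frac14,4]$. For $v\in B_V$ define
\[
f=M\beta(F/M),\qquad k=\beta'(F/M)\,Q(F),\qquad\text{so that}\qquad \cT f=k/\eps
\]
by (S1). If $|\alpha|\le\Lambda^{-1/2}$, then $\frac23\le M_\alpha/M\le\frac32$ on $B_V$. Hence
\begin{equation}\label{trunc}
|f-M_\alpha|\le C\sqrt M\,|\sqrt F-\sqrt{M_\alpha}|,\qquad |F-f|\le Ch^2\qquad\text{on }B_V .
\end{equation}
Let $d(v)=\iint q^2\,\mathsf b\,d\omega\,dv_*$ and $n_\alpha(v)=\iint(\sqrt{F_*}-\sqrt{M_{\alpha*}})^2\,\mathsf b\,d\omega\,dv_*$. Then $\int d\,dv=D$ and $\int Mn_\alpha\,dv\le CE_\alpha$.

\begin{lemma}\label{collision}
If $|\alpha|\le\Lambda^{-1/2}$, then
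\begin{gather}
|Q(F)|\le d+2\Big(dF\iint F_*\,\mathsf b\,d\omega\,dv_*\Big)^{1/2}\le d+C\sqrt{dF(\nu+n_\alpha)},\label{Qbound}\\
\Big|\int_{B_V}\zeta k\,dv\Big|\la D+\sqrt{DE_\alpha}+\eps^{10}.\label{defect}
\end{gather}
\end{lemma}

\begin{proof}
The identity $F'F'_*-FF_*=q^2+2q\sqrt{FF_*}$ gives \eqref{Qbound}. For \eqref{defect}, let $\psi=\one_{B_V}\beta'(F/M)\zeta$. Then $|\int\psi q^2d\lambda|\le CV^2D$. Write
\[
\sqrt{FF_*}=\sqrt{M_\alpha M_{\alpha*}}+(\sqrt F-\sqrt{M_\alpha})\sqrt{M_{\alpha*}}+\sqrt F\,(\sqrt{F_*}-\sqrt{M_{\alpha*}}).
\]
Since $F\le4M$ on the support of $\psi$, the last two terms contribute at most $CV^2\sqrt{DE_\alpha}$ to $\int\psi q\sqrt{FF_*}\,d\lambda$. The collision symmetries give $\int\zeta q\sqrt{M_\alpha M_{\alpha*}}\,d\lambda=0$, so in the first term we may replace $\psi$ by $\psi-\zeta$. At points of $B_V$ where $\psi\ne\zeta$ we have $M_\alpha\le C(\sqrt F-\sqrt{M_\alpha})^2$. The first term is therefore at most $C\sqrt D\,(V^2\sqrt{E_\alpha}+\eps^{10})$.
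\end{proof}

\subsection{Covering the Singular Set}

We now cover the points where \eqref{mostly} fails. The following lemma turns a bound on the variation along lines into such a covering.

\begin{lemma}\label{cover}
Let $R\ge1$ and $\chi:\R\times\T^3\times B_R\to[0,1]$, and suppose that
\[
\|\chi\|_{L^1}\le A\sqrt\eps,\qquad \|\chi(z+\ell\hat v,v)-\chi(z,v)\|_{L^1_{z,v}}\le A|\ell|\quad\text{for all }\ell\in\R .
\]
Put $\bar\chi=\int\chi\,dv$. Let $0<y<1$, and let $n$ be an integer with $2^{-n}\le\sqrt\eps$. Then $\{\bar\chi>y\}$ is covered by a set $Z$ and by open balls with radii $r_i\in[2^{-n},C\sqrt\eps]$ which meet the support of $\bar\chi$, where
\[
\sum_ir_i^3+2^n|Z|\le CR^3n^5y^{-2}A .
\]
\end{lemma}

\begin{proof}
Let $\hat\chi(\xi,v)$ be the Fourier transform in $z$. As $0\le\chi\le1$, the hypotheses also bound the squares of the $L^2$ norms. Applying Plancherel's theorem and averaging over $0<\ell<2/L$, we get
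\[
\iint_{|\xi\cdot\hat v|\ge L}|\hat\chi|^2\le CA/L\quad\text{for all }L>0,\qquad \iint|\hat\chi|^2\le CA .
\]
If $|\xi|\sim2^j$ with $j\ge1$, then $|\{v\in B_R:|\xi\cdot\hat v|\le L\}|\le CR^3L2^{-j}$. Split the integral defining $\bar\chi$ into the regions $|\xi\cdot\hat v|\le1$, $|\xi\cdot\hat v|>2^j$, and the $j$ dyadic regions between them. The Cauchy--Schwarz inequality gives
\[
\int_{|\xi|\sim2^j}\Big|\int\hat\chi\,dv\Big|^2\le CR^3j^22^{-j}A .
\]
Hence translation by a vector of length $O(2^{-j})$ changes $\bar\chi$ by at most $(CR^3j^22^{-j}A)^{1/2}$ in $L^2$. If $\mathbb E_j$ denotes averaging over the dyadic cubes of side $2^{-j}$, it follows that
\begin{equation}\label{besov}
\|\bar\chi-\mathbb E_j\bar\chi\|_2^2\le CR^3j^22^{-j}A .
\end{equation}
Take $j_0\le n$ with $2^{-j_0}\sim\sqrt\eps$ and write
\[
\bar\chi=\mathbb E_{j_0}\bar\chi+\sum_{j_0<j\le n}(\mathbb E_j-\mathbb E_{j-1})\bar\chi+(\bar\chi-\mathbb E_n\bar\chi).
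\]
Where $\bar\chi>y$, one of these terms exceeds $y/(n+2)$. The set where the first term does so is a union of cubes of side $r=2^{-j_0}$, with $\sum r^3\le CnA/y$. For the $j$th term of the sum it is a union of cubes of side $r=2^{-j}$, with $\sum r^3\le CR^3n^4y^{-2}A$ by \eqref{besov}. For the last term it is a set $Z$ with $|Z|\le CR^3n^4y^{-2}2^{-n}A$. Finally, enclose each cube in a ball of radius twice its side.
\end{proof}

Let $X=[0,\tau+2]\times\T^3$.

\begin{lemma}\label{regular}
There is a countable union $\cH$ of open balls $\cB(\tilde z_i,r_i)$ meeting $X$, with $r_i\le C\sqrt\eps$ and
\begin{equation}\label{holes}
\sum_ir_i^3\log^2(2/r_i)\la\mu ,
\end{equation}
and there are functions $\alpha(z)$ and $\fd(z,v)\ge0$, vanishing on $\cH$, with the following properties. The first two bounds in \eqref{alpha} hold, and $\cD=\int_{B_V}\fd\,dv$ satisfies $\int_X\cD\la\eps\delta^2$. For a.e.\ $z\in X\setminus\cH$ and $v\in B_V$,
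\begin{equation}\label{reg}
|f-M_\alpha|^2\le M\fd,\qquad |k|\le\sqrt{M\fd}+\fd,\qquad \Big|\int_{B_V}\zeta k\,dv\Big|\le\cD .
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth $\Theta$ with $0\le\Theta\le1$, $\Theta=0$ on $[0,\frac12]$ and $\Theta=1$ on $[1,\infty)$. We apply Lemma \ref{cover} to functions $\chi$ on $X\times B_R$, extended by zero in time. We may take
\[
A=\|\cT\chi\|_{L^1(X\times B_R)}+C\eps^{-1/2}\sup_t\|\chi(t)\|_{L^1},
\]
where the last term also accounts for the jumps at $t=0$ and $t=\tau+2$.

\emph{Step 1: the main covering.} Let $\chi_0=\Theta(\Lambda|\sqrt{F/M}-1|)$ on $X\times B_{R_0}$. By \eqref{basic}, the set where $\chi_0(t)\ne0$ has measure $\la\delta^2$ for each $t$. By \eqref{Qbound} with $\alpha=0$, \eqref{basic} and the Cauchy--Schwarz inequality,
\[
\|\cT\chi_0\|_{L^1}\la\eps^{-1}\big(\eps\delta^2+\sqrt{\eps\delta^2}\cdot\delta\big)\la\mu .
\]
So $A\la\mu$. Lemma \ref{cover} with $y=\Lambda^{-1}$ and $n=\lceil10V^2\rceil$ gives balls satisfying \eqref{holes} and a set $Z_0$ with $|Z_0|\le e^{-6V^2}$. Outside these, \eqref{mostly} holds.

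\emph{Step 2: very large values of $F$.} The set $Z_0$ is tiny, but the gas on it may be extremely dense. Let $R=\eps^{-10}$, and let $K$ range over the powers of $2$ starting from the smallest one, $K_0$, above $e^{3V^2}$. Put $\chi_K=\Theta(F/K^{1/3})$ on $X\times B_{2R}$. By the first inequality in \eqref{Qbound} and the bounds on mass and energy, we may take $A\le\eps^{-C}K^{-1/6}$.

Lemma \ref{cover} with $y=K^{-1/24}$ and $n=2\log_2K$ gives balls and a set $Z_K$ with
\[
\sum r_i^3\log^2(2/r_i)\le\eps^{-C}K^{-1/13},\qquad |Z_K|\le\eps^{-C}K^{-2}.
\]
Outside these,
\begin{equation}\label{dense}
\big|\{v\in B_{2R}:F\ge K^{1/3}\}\big|\le K^{-1/24}.
\end{equation}
Let $\cH$ be the union of all the balls of Steps 1 and 2. Since $K_0$ exceeds every power of $1/\eps$, \eqref{holes} holds.

\emph{Step 3: collisions on $Z=(X\cap Z_0)\setminus\cH$.} We claim that
\begin{equation}\label{Zbound}
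\int_Z\int_{B_V}|k|\,dv\,dz\le C\eps\delta^2 .
\end{equation}
We have $|F'F'_*-FF_*|\le Cq^2+FF_*\one_{\{F'F'_*\ge FF_*/2\}}$, and the term $q^2$ is controlled by \eqref{basic}. It remains to integrate $MF_*$, with respect to $d\lambda\,dz$, over the set where
\[
z\in Z,\qquad v\in B_V,\qquad F\ge M/4,\qquad F'F'_*\ge FF_*/2 .
\]
The region $|v_*|>R$ contributes at most $C/R$, by the energy bound. The region $|v_*|\le R$, $F_*<K_0$ contributes at most $CK_0R^4|Z_0|\le\eps^{10}$.

Now let $|v_*|\le R$ and $K\le F_*<2K$. The points $z\in Z_K$ contribute at most $CKR^4|Z_K|$. At the other points we use $F\ge cK^{-1/6}$, which gives $F'F'_*\ge K^{2/3}$. Hence $v'$ or $v'_*$ belongs to the set in \eqref{dense}. Since $|v|^\gamma\in L^p_{\rm loc}$ for some $p>1$, H\"older's inequality and \eqref{measure} bound the integral in $(v,\omega)$ by $CR^CK^{-c}$. We then integrate $F_*$ using the bound on the mass. The sum over $K\ge K_0$ of all these contributions is at most $\eps^{10}$, which proves \eqref{Zbound}.

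\emph{Step 4.} On $Z$ let $\alpha=0$ and $\fd=C(M+V^2|k|)$. On $X\setminus(\cH\cup Z)$ take $\alpha$ from Lemma \ref{coercive}, and let
\[
\fd=C\Lambda^C\big\{\nu(\sqrt F-\sqrt{M_\alpha})^2+d+Mn_\alpha+(D+\eps^{10})M\big\}.
\]
Then \eqref{reg} follows from \eqref{trunc} and Lemma \ref{collision}. The bound on $\int\cD$ follows from \eqref{basic}, \eqref{alpha} and \eqref{Zbound}.
\end{proof}

\subsection{Oscillation of the Local Maxwellian}

We shall compare values of $\alpha$ along segments that avoid $\cH$. To ensure that there are enough such segments, we enlarge $\cH$ by means of the potential
\[
I(z)=\sum_i\Big(\frac{r_i}{r_i+|z-\tilde z_i|}\Big)^3 .
\]
Let $\kappa\in(0,\frac18)$ be a small constant, to be fixed in the next proof. There is an open set
\begin{equation}\label{O}
\cO=\bigcup_j\cB(y_j,\varrho_j),\qquad \sum_j\varrho_j^3\la\mu,\qquad\text{such that } I\le\kappa\text{ on }X\setminus\cO .
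\end{equation}
To see this, let $\mathfrak n$ be the measure with mass $r_i^3\log^2(2/r_i)$ at each $\tilde z_i$. Suppose that $z\in X$ and $\mathfrak n(\cB(z,\varrho))\le c\kappa\varrho^3$ for all $\varrho>0$. Then $|z-\tilde z_i|\ge r_i$ for all $i$. The indices with $|z-\tilde z_i|\sim2^{-l}$ therefore contribute at most $Cc\kappa(1+|l|)^{-2}$ to $I(z)$, and $I(z)\le\kappa$ if $c$ is small. Vitali's lemma and \eqref{holes} cover the remaining points of $X$ as required.

Put $\cG=([0,\tau+1]\times\T^3)\setminus\cO$. This set is disjoint from $\cH$.

\begin{lemma}\label{osc}
There is $g\ge0$ with $\int_{\cG}g^2\la\eps\delta^2$ such that, for all $z,z'\in\cG$ outside a null set,
\[
|\alpha(z)-\alpha(z')|\le g(z)+g(z')\qquad\text{whenever }|z-z'|\le3\eps .
\]
\end{lemma}

\begin{proof}
We use the scales $r=\Lambda^j\eps$, $j\ge1$, up to the first one exceeding $\sqrt\eps$. Define
\[
\Gamma_r(z)=\{z+\ell\hat v:\ r\le\ell\le2r,\ |v|\le1\},\qquad
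\Gamma^*_r(z)=\{z+\ell\hat v:\ \tfrac r2\le\ell\le3r,\ |v|\le2\}.
\]
On these sets Lebesgue measure is comparable to $r^3\,d\ell\,dv$. Call the segment $[z,y]$ \emph{clear} if it avoids $\cH$. All the points used below lie in $X$.

\emph{Step 1: clear segments.} Let $y=z+\ell\hat v\in\Gamma_r^*(z)$, with $[z,y]$ clear. By \eqref{reg}, $|\log(f/M)-\alpha\cdot\zeta|\le C\sqrt\fd$ at both endpoints. The increment of $\log(f/M)$ along the segment is bounded by $C$, and also by $C\eps^{-1}\int(\sqrt\fd+\fd)\,d\ell$. Using $\min(1,a+a')^2\le2a^2+2a'$ and $r\ge\eps$, we get
\begin{equation}\label{link}
|(\alpha(y)-\alpha(z))\cdot\zeta(v)|^2\le C\Big\{\fd(z,v)+\fd(y,v)+\frac r{\eps^2}\int_0^{3r}\fd(z+\ell'\hat v,v)\,d\ell'\Big\}.
\end{equation}
By Fubini's theorem, this holds for a.e.\ $z$ and a.e.\ such $y$. Let $\mathfrak e_r(z)^2$ be the average over $y\in\Gamma_r^*(z)$ of the expression in braces. Then
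\begin{equation}\label{er}
\|\mathfrak e_r\|_{L^2([0,\tau+3/2]\times\T^3)}\le C\,\frac r\eps\,\Big(\int_X\cD\Big)^{1/2}\la\frac{r\delta}{\sqrt\eps}.
\end{equation}

The velocities $v\in B_2$ for which the segment meets $\cB(\tilde z_i,r_i)$ have measure at most $C$ times the $i$th term of $I(z)$. So the proportion of $y\in\Gamma_r^*(z)$ for which $[z,y]$ is not clear is at most $CI(z)$. Furthermore,
\begin{equation}\label{A1}
\avg_{\Gamma_r(z)}I\le CI(z).
\end{equation}
This is checked term by term. If $r_i+|z-\tilde z_i|\ge10r$, the $i$th term is comparable on $\Gamma_r(z)$ to its value at $z$. Otherwise its average is at most $Cr_i^3/r^3$, since $|z|^{-3}$ is locally integrable in $\R^4$.

\emph{Step 2: triangulation.} Let $Y_r(z)$ be the least number such that $|\alpha(y)-\alpha(z)|\le Y_r(z)$ on at least half of $\Gamma_r(z)$. We claim that there is a constant $\kappa_1>0$ such that, if $I(z),I(z')\le\kappa_1$ and $|z-z'|\le3r/\Lambda$, then
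\begin{equation}\label{triangle}
|\alpha(z)-\alpha(z')|\le C\Lambda^{-1}Y_r(z)+C\mathfrak e_r(z)+C\mathfrak e_r(z').
\end{equation}
Indeed, $\Gamma_r(z)\subset\Gamma_r^*(z')$. By Step 1, there is a set $\Gamma'$ filling at least a quarter of $\Gamma_r(z)$ on which $[z,y]$ and $[z',y]$ are clear and $|\alpha(y)-\alpha(z)|\le Y_r(z)$. Let $v$ and $\bar v$ be the velocities of these two segments. Then $|v-\bar v|\le C/\Lambda$, and
\begin{align*}
(\alpha(z)-\alpha(z'))\cdot\zeta(\bar v)={}&(\alpha(y)-\alpha(z'))\cdot\zeta(\bar v)-(\alpha(y)-\alpha(z))\cdot\zeta(v)\\
&-(\alpha(y)-\alpha(z))\cdot(\zeta(\bar v)-\zeta(v)).
\end{align*}
By \eqref{link}, the root mean square over $\Gamma'$ of the right side is bounded by the right side of \eqref{triangle}. The measure of $\{v\in B_2:|a\cdot\zeta(v)|\le\eta\}$ tends to zero with $\eta$, uniformly over unit vectors $a\in\R^5$. So the root mean square of the left side is at least $c|\alpha(z)-\alpha(z')|$. This proves \eqref{triangle}.

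\emph{Step 3: iteration.} By \eqref{A1} we can fix $\kappa\le\kappa_1$ so that, for $z\in\cG$, we have $I\le\kappa_1$ on at least three quarters of $\Gamma_r(z)$. Apply \eqref{triangle} at the scale $\Lambda r$ to these points $z'\in\Gamma_r(z)$. With Chebyshev's inequality we obtain
\[
Y_r(z)\le C\Lambda^{-1}Y_{\Lambda r}(z)+C\mathfrak e_{\Lambda r}(z)+C\Big(\avg_{\Gamma_r(z)}\mathfrak e_{\Lambda r}^2\Big)^{1/2}.
\]
By \eqref{er}, the numbers $\mathsf y_r=\|Y_r\|_{L^2(\cG)}/r$ satisfy
\[
\mathsf y_r\le C\mathsf y_{\Lambda r}+C\Lambda^C\delta/\sqrt\eps .
\]
Since $\|\alpha\|_{L^2(X)}\le C\delta$, we also have $\mathsf y_r\le C\delta/\sqrt\eps$ for $r\ge\sqrt\eps$. There are at most $\sqrt V$ scales, and $C^{\sqrt V}$ is a fixed power of $\Lambda$. Therefore $\mathsf y_{\Lambda\eps}\la\delta/\sqrt\eps$. The lemma follows from \eqref{triangle} with $r=\Lambda\eps$ and $g=C(Y_r+\mathfrak e_r)$.
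\end{proof}

\subsection{Construction of the Fluid Variables}

\begin{proof}[Proof of Lemma \ref{fluid}]
Let $\cB^+$ be the half of the unit ball of $\R^4$ with positive time coordinate. Fix $0\le\phi\in C_c^\infty(\cB^+)$ with integral one, and set
\[
[a](z)=\int\phi(y)\,a(z+\eps y)\,dy,\qquad [a]^*(z)=\int_{\cB^+}a(z+\eps y)\,dy .
\]
Then $|[a]|+\eps|\partial[a]|\le C[|a|]^*$.

\emph{Step 1: the set $\Omega$.} Call a ball in \eqref{O} small if $\varrho_j\le\eps$, and large otherwise. We cannot afford to remove an $\eps$-neighborhood of each small ball. Instead we cut off along lines, using
\[
p(z,v)=\min\big\{1,\ \eps^{-1}\inf\{|\ell|:z+\ell\hat v\in\cO\}\big\}.
\]
This function vanishes on $\cO$ and is Lipschitz along lines, with $|\cT p|\le\eps^{-1}\one_{\{0<p<1\}}$ a.e.

Let $\pi(z)$ be the $M\,dv$-measure of the set of $v\in B_V$ such that $\{z+\ell\hat v:|\ell|\le\eps\}$ meets a small ball. For one ball and one $v$, the corresponding points $z$ have measure at most $C\eps\jv\varrho_j^3$. Hence $\int\pi\,dz\la\eps\mu$. On $[0,\tau]\times\T^3$ define
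\[
N=[\one_{\cG}\,g^2+\cD]^*,\qquad P=[\pi]^* .
\]
Then
\begin{equation}\label{NP}
\int N\,dz\la\eps\delta^2,\qquad \int P\,dz\la\eps\mu,\qquad \sup_t\int P(t,x)\,dx\la\mu .
\end{equation}
Let $c_1$ be a small constant. A maximal $2\eps$-separated subset of $\{N+P\ge c_1\}$ has $\la\eps^{-3}\mu$ points, because the corresponding half balls are disjoint. The balls $\cB(z_l,R_l)$ are the closed balls of radius $2\eps$ around these points, together with the closed balls $\cB(y_j,4V\varrho_j)$ for the large balls in \eqref{O}. They satisfy $R_l\ge\eps$ and $\sum R_l^3\la\mu$.

If $z\in\Omega$, no large ball affects $p$ on $(z+\eps\cB^+)\times B_V$. Hence on $\Omega$,
\begin{equation}\label{goodset}
N+P\le c_1,\qquad \Big[\int_{B_V}\one_{\{p<1\}}M\,dv\Big]^*\le P,\qquad [\one_{\cG}]\ge\tfrac12 .
\end{equation}

\emph{Step 2: a mollified distribution.} On $\Omega$ let
\[
\bar\alpha=\frac{[\one_{\cG}\,\alpha]}{[\one_{\cG}]},\qquad \bar M=M_{\bar\alpha},\qquad
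\bar f=\bar M+\one_{B_V}\big([pf]-[p]\,\bar M\big).
\]
When $\bar\alpha$ or $\bar M$ appears inside brackets, it is held fixed at the base point $z$. Lemma \ref{osc} gives $[\one_{\cG}|\alpha-\bar\alpha|^2]^*\le CN$. With \eqref{reg}, this yields
\begin{equation}\label{close}
|\partial\bar\alpha|\le\frac{C\sqrt N}\eps,\qquad \Big[\one_{\cG}\int_{B_V}\frac{|f-\bar M|^2}M\,dv\Big]^*\le CN .
\end{equation}
Define $U=\int\zeta\bar f\,dv$ and $\Phi=\int v\otimes\zeta\,\bar f\,dv$. These are smooth on $\Omega$. By \eqref{close}, they differ from the corresponding moments of $\bar M$ by $O(\sqrt N)$, and $|\partial U|\le C\sqrt N/\eps$. If $c_1$ is small, $U$ stays in a small neighborhood of $U_M=\int\zeta M\,dv$.

Write $U=(\rho,\rho\fu,\frac12\rho|\fu|^2+\frac32\rho T)$, and let $\mathcal F(U)$ be the Euler flux, that is, the flux of the Maxwellian with moments $U$. Then
\[
\Phi=\mathcal F(U)+\mathsf r,\qquad |\mathsf r|\le C\sqrt N,
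\]
and the mass component of $\mathsf r$ is zero.

\emph{Step 3: the equations.} Since $\cT$ commutes with $[\,\cdot\,]$,
\[
\cT\bar f=(1-\one_{B_V}[p])\,\cT\bar M+\one_{B_V}\big[(\cT p)(f-\bar M)\big]+\eps^{-1}\one_{B_V}[pk].
\]
We estimate $e=\partial_tU+\nabla\cdot\Phi=\int\zeta\,\cT\bar f\,dv$. By \eqref{goodset} and \eqref{close}, the first term contributes $\la(P+\eps^{10})\sqrt N/\eps$, and the second $\la\sqrt{PN}/\eps$. For the third term, write $pk=k-(1-p)k$. At the points of $\cG\cap(z+\eps\cB^+)$, \eqref{reg} gives
\[
\Big|\int_{B_V}\zeta pk\,dv\Big|\la\cD+\sqrt{\pi\cD},
\]
while $p=0$ at the other points of $z+\eps\cB^+$. Altogether, using \eqref{NP},
\[
|e|\la\eps^{-1}\big(N+\sqrt{(P+\eps^{10})N}\,\big),\qquad \|e\|_{L^1(\Omega)}\la\delta\sqrt\mu .
\]
The first equation in \eqref{euler} holds with $e_0$ the mass component of $e$.

Let $s=\log(T^{3/2}/\rho)$. The function $\eta(U)=\rho s$ is an entropy of the Euler system, with flux $\rho s\fu$. Therefore
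\[
\partial_t(\rho s)+\nabla\cdot(\rho s\fu)=\eta'(U)\cdot(e-\nabla\cdot\mathsf r).
\]
This gives the second equation in \eqref{euler}, with $J=-\eta'(U)\cdot\mathsf r$ and $|e_1|\le C(|e|+N/\eps)$. Now \eqref{errors} follows from \eqref{NP}.

\emph{Step 4: time slices.} Let $\mathsf u=\int_{B_V}\zeta(f-M)\,dv$, and on $\Omega$ let
\[
L=|\bar\alpha|^2+\Big[\int_{B_V}M^{-1}|f-M|^2\,dv\Big]^* .
\]
By \eqref{basic}, \eqref{alpha} and \eqref{trunc}, $\int_{\Omega_t}L\,dx+\|\mathsf u(t)\|_2^2\le C\delta^2$ for every $t$. The identity
\[
\bar f-M=(1-\one_{B_V}[p])(\bar M-M)+\one_{B_V}[p(f-M)]
\]
shows that $|U-U_M|\le C\sqrt L$, which gives the first bound in \eqref{slice}. It also shows that
\[
|U-U_M-[\mathsf u]|\la\sqrt{PL}+\eps^{10}.
\]
Let $\mathsf l$ be the linear form on $\R^5$ with $\mathsf l(\zeta)=\frac12(|v|^2-5)$. Then $s=\mathsf l(U-U_M)+O(|U-U_M|^2)$. By \eqref{NP}, and since $|\T^3\setminus\Omega_t|\la\mu$,
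\[
\big\|\one_{\Omega_t}s-\mathsf l([\mathsf u](t))\big\|_{L^1(\T^3)}\la\delta\sqrt\mu .
\]

It remains to remove the mollification and the truncation. Let $\|\varphi\|_{C^1}\le1$ and $t\le t'\le t+\eps$. The equation $\cT f=k/\eps$, the bound \eqref{defect} with $\alpha=0$, and \eqref{basic} give
\[
\Big|\int\varphi\,(\mathsf u(t')-\mathsf u(t))\,dx\Big|\la\eps\delta+\frac1\eps\int_t^{t+\eps}\!\!\int\big(D+\sqrt{D\cE}+\eps^{10}\big)\la\delta^2 .
\]
A spatial shift of size $\eps$ changes $\int\varphi\,\mathsf u\,dx$ by $O(\eps\delta)$. Finally, $\|\mathsf l(\mathsf u(t))-\mathcal S(t)\|_{L^1}\la\delta^2$ by \eqref{trunc} and \eqref{basic}. This proves \eqref{slice}.
\end{proof}

\subsection{Construction of the Weight}

\begin{proof}[Proof of Lemma \ref{weight}]
Take smooth functions $\chi_l,\psi_l$ with values in $[0,1]$, whose derivatives of order $j\le2$ are $O(R_l^{-j})$. We choose $\chi_l$ equal to $1$ on $\cB(z_l,2R_l)$ and supported in $\cB(z_l,3R_l)$. We choose $\psi_l$ equal to $1$ on $\cB(z_l,3R_l)$ and supported in $\cB(z_l,4R_l)$. With $\chi=\prod_l(1-\chi_l)$, the functions
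\[
\tilde\rho=1+\chi(\rho-1),\qquad \tilde\jmath=\chi\rho\fu
\]
are smooth on $[0,\tau]\times\T^3$. Moreover $\tilde e=\partial_t\tilde\rho+\nabla\cdot\tilde\jmath$ satisfies
\[
\|\tilde e\|_{L^1}\le\|e_0\|_{L^1(\Omega)}+C\sum R_l^3\la\mu .
\]

Let $\mathcal L=\tilde\rho\,\partial_t+\tilde\jmath\cdot\nabla-\eps\Delta$. Since $R_l\ge\eps$, we have $|\mathcal L\psi_l|\le C/R_l$. So there is a smooth $\Sigma\ge0$ with $\Sigma\ge|\mathcal L\psi_l|$ for every $l$ and $\|\Sigma\|_{L^1}\le C\sum R_l^3$. Solve the linear parabolic problem
\[
\mathcal Lw=\Sigma\,(2-w),\qquad w|_{t=0}=2-2\prod_l(1-\psi_l)|_{t=0}.
\]
Each $\psi_l$ is a subsolution. By the maximum principle, $0\le w\le2$ and $w\ge\psi_l$ for all $l$. Integration by parts gives
\[
\frac d{dt}\int\tilde\rho\,(w+w^2)\,dx+2\eps\int|\nabla w|^2\,dx\le C\int(\Sigma+|\tilde e|)\,dx .
\]
Since $\int w(0)\,dx\le C\sum R_l^3$, we obtain $\sup_t\int w\,dx+\eps\iint|\nabla w|^2\la\mu$.

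Let $\Upsilon$ be smooth, convex and nonincreasing, with $\Upsilon(0)=1$ and $\Upsilon=0$ on $[\frac12,\infty)$. Put $W=\Upsilon(w)$. Then
\[
\mathcal LW=\Upsilon'(w)\,\Sigma\,(2-w)-\eps\,\Upsilon''(w)|\nabla w|^2\le0 .
\]
The set $\{w<1\}$ avoids every $\cB(z_l,3R_l)$. Hence $\tilde\rho=\rho$ and $\tilde\jmath=\rho\fu$ near the support of $W$. Finally $1-W\le Cw$ and $|\nabla W|\le C|\nabla w|$.
\end{proof}

\section{Acoustic Limit}

\subsection{Testing against Acoustic Solutions}

We first record that $F$ is close to an infinitesimal Maxwellian.

\begin{lemma}\label{relax}
There is $\tilde\alpha$ with $\|\tilde\alpha\|_{L^2([0,\tau]\times\T^3)}\le C\delta$ such that
\[
\int_0^\tau\!\!\iint\jv^2\,|F-M-(\tilde\alpha\cdot\zeta)M|\,dv\,dx\,dt\la\delta^2+\sqrt\eps\,\delta .
\]
\end{lemma}

\begin{proof}
Where $\cE>c\Lambda^{-3}$, put $\tilde\alpha=0$. There the integral in $v$ is at most $C(\sqrt\cE+\cE)\la\cE$. At the other points \eqref{mostly} holds by Chebyshev's inequality, if $c$ is small, and we let $\tilde\alpha$ be the vector $\alpha$ of Lemma \ref{coercive}. Since
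\begin{equation}\label{square}
F-M_\alpha=2\sqrt{M_\alpha}\,(\sqrt F-\sqrt{M_\alpha})+(\sqrt F-\sqrt{M_\alpha})^2,
\end{equation}
the integral in $v$ is then at most $C(\sqrt{E_\alpha}+\cE+|\alpha|^2)$. We conclude by \eqref{alpha} and \eqref{basic}.
\end{proof}

\begin{lemma}\label{dual}
Let $(\sigma,u,\theta)$ be any $C^2$ solution of \eqref{acoustic} on $[0,\tau]$, and let $\Gamma=\sigma+u\cdot v+\frac12\theta(|v|^2-3)$. Then for all $t\in[0,\tau]$,
\[
\Big|\iint\Gamma(t)G^\eps(t)-\iint\Gamma(0)G^\eps(0)\Big|\le C\,\mathcal R\,\|(\sigma,u,\theta)\|_{C^2}.
\]
\end{lemma}

\begin{proof}
Put $\mathsf n=\int(F-M)\,dv$, $\mathsf j=\int vF\,dv$ and $\mathsf A=\int(v\otimes v-\frac13|v|^2\mathrm{Id})F\,dv$. Then (S3) reads
\[
\partial_t\mathsf n+\nabla\cdot\mathsf j=0,\qquad
\partial_t\mathsf j+\nabla\big(\tfrac53\mathsf n+\tfrac23\mathcal S\big)+\nabla\cdot(\mathsf A+\mathfrak m)=0 .
\]
By Lemma \ref{relax} and (S3), the total variation of $\mathsf A+\mathfrak m$ on $[0,\tau]\times\T^3$ is $\la\delta^2+\sqrt\eps\,\delta$.

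We have $\int\Gamma(F-M)\,dv=(\sigma+\theta)\mathsf n+u\cdot\mathsf j+\theta\mathcal S$. Test the two equations with $\sigma+\theta$ and $u$, and use \eqref{acoustic}. This gives
\[
\delta\iint\Gamma G^\eps\Big|_0^t=\int\theta\,\mathcal S\,dx\Big|_0^t-\int_0^t\!\!\int\partial_t\theta\;\mathcal S+\int_0^t\!\!\int\nabla u:(\mathsf A+\mathfrak m).
\]
The first two terms on the right cancel if $\mathcal S$ is replaced throughout by $\mathcal S(0)$. Theorem \ref{entropy} bounds the error in this replacement.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\emph{Part (i).} Fix $t$ and prescribe smooth values of a test solution $\Gamma$ at time $t$. By Lemma \ref{dual}, the hypothesis on the data, and the unitarity of the acoustic group,
\[
\iint\Gamma(t)G^\eps(t)\longrightarrow\iint\Gamma(0)G(0)=\iint\Gamma(t)G(t).
\]
This is the convergence of the moments at time $t$.

By Lemma \ref{relax}, $\jv^2(G^\eps-\delta^{-1}(\tilde\alpha\cdot\zeta)M)\to0$ in $L^1$, and $\tilde\alpha/\delta$ is bounded in $L^2$. So $\jv^2G^\eps$ is weakly relatively compact in $L^1$, and every limit point of $G^\eps$ has the form \eqref{G}. Lemma \ref{dual} also shows that the tested moments are bounded uniformly in $t$. By dominated convergence, they identify the limit as $G$.

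\emph{Part (iii).} Let $\Gamma=G/M$. For every $t$,
\begin{equation}\label{relent}
H(F|M^\delta)=H(F|M)-\delta^2\iint\Gamma G^\eps+\frac{\delta^2}2\iint\Gamma^2M+O(\delta^3).
\end{equation}
The first term on the right is at most its initial value, by (S2). The second changes by $O(\delta^2\mathcal R)$, by Lemma \ref{dual}. The third is constant. Hence
\[
H(F(t)|M^\delta(t))\le H(F_0|M^\delta(0))+C\delta^2\mathcal R .
\]
Next we use \eqref{square} with $M^\delta$ in place of $M_\alpha$, together with \eqref{basic} and $\|\jv^2(M^\delta-M-\delta G)\|_{L^1}\le C\delta^2$. This gives
\[
\|\jv^2(G^\eps-G)\|_{L^1}\le C\delta^{-1}H(F|M^\delta)^{1/2}+C\Lambda^C\delta ,
\]
and (iii) follows.

\emph{Part (ii).} Let $\tilde G$ come from a smooth acoustic solution whose data are at distance $\eta$ from $(\sigma^0,u^0,\theta^0)$ in the unitary norm, and define $\tilde M^\delta$ accordingly. By \eqref{relent} at $t=0$ and the hypotheses, $\delta^{-2}H(F_0^\eps|\tilde M^\delta(0))\to\frac12\eta^2$. In the last display of part (iii), the constant in front of the entropy term can be taken independent of $\tilde G$ once $\eps$ is small. Therefore
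\[
\limsup_{\eps\to0}\ \sup_{0\le t\le\tau}\|\jv^2(G^\eps-\tilde G)(t)\|_{L^1}\le C\eta ,
\]
with $C$ independent of $\tilde G$. By unitarity, $\|\jv^2(G-\tilde G)(t)\|_{L^1}\le C\eta$ for all $t$. Letting $\eta\to0$ completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, Entropy dissipation and long-range interactions, \emph{Arch. Ration. Mech. Anal.} 152 (2000), 327--355.

\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, The acoustic limit for the Boltzmann equation, \emph{Arch. Ration. Mech. Anal.} 153 (2000), 177--204.

\bibitem{CCF} A. Chambolle, S. Conti and G. Francfort, Korn--Poincar\'e inequalities for functions with a small jump set, \emph{Indiana Univ. Math. J.} 65 (2016), 1373--1399.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989), 321--366.

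\bibitem{DL2} R. J. DiPerna and P.-L. Lions, Global solutions of Boltzmann's equation and the entropy inequality, \emph{Arch. Ration. Mech. Anal.} 114 (1991), 47--55.

\bibitem{Go} F. Golse, From the kinetic theory of gases to continuum mechanics, arXiv:1009.4502.

\bibitem{GL} F. Golse and C. D. Levermore, Stokes--Fourier and acoustic limits for the Boltzmann equation: convergence proofs, \emph{Comm. Pure Appl. Math.} 55 (2002), 336--393.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988), 110--125.

\bibitem{GS} F. Golse and L. Saint-Raymond, The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials, \emph{J. Math. Pures Appl.} 91 (2009), 508--552.

\bibitem{Gr} H. Grad, Asymptotic theory of the Boltzmann equation II, in \emph{Rarefied Gas Dynamics}, Vol.~I, Academic Press, 1963, 26--59.

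\bibitem{GHW} Y. Guo, F. Huang and Y. Wang, Hilbert expansion of the Boltzmann equation with specular boundary condition in half-space, arXiv:2008.07705.

\bibitem{GJJ} Y. Guo, J. Jang and N. Jiang, Acoustic limit for the Boltzmann equation in optimal scaling, \emph{Comm. Pure Appl. Math.} 63 (2010), 337--361; arXiv:0901.2290.

\bibitem{Ha} P. Haj{\l}asz, Sobolev spaces on an arbitrary metric space, \emph{Potential Anal.} 5 (1996), 403--415.

\bibitem{JJ} J. Jang and N. Jiang, Acoustic limit of the Boltzmann equation: classical solutions, arXiv:0904.4459.

\bibitem{JLM} N. Jiang, C. D. Levermore and N. Masmoudi, Remarks on the acoustic limit for the Boltzmann equation, \emph{Comm. Partial Differential Equations} 35 (2010), 1590--1609; arXiv:0903.5086.

\bibitem{LM} P.-L. Lions and N. Masmoudi, From the Boltzmann equations to the equations of incompressible fluid mechanics, II, \emph{Arch. Ration. Mech. Anal.} 158 (2001), 195--211.

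\bibitem{Sa} P. Sampaio, Hydrodynamic limits for the Boltzmann--Fermi--Dirac equation: acoustic and Stokes--Fourier, arXiv:2609.30231.

\bibitem{WWX} G. Wang, T. Wu and L. Xiong, Acoustic limit of Boltzmann equations for gas mixture, arXiv:2603.21646.

\end{thebibliography}

\end{document}
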